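# Two walkers decide: exact conditions for mean-field behaviour of voter models and coalescing Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary sequence of finite irreducible Markov chains, we prove that voter densities converge to the Wright–Fisher diffusion, and sample genealogies to Kingman's coalescent, if and only if the meeting time of two stationary walkers is asymptotically exponential. No reversibility, symmetry, rate bound or mixing hypothesis is needed. The main step shows that an almost exponential meeting time forces the chain to mix. We also give conditions of optimal order for the mean-field law of the consensus time. For transitive chains, reversible or not, we show that the Aldous–Fill condition is necessary and sufficient, and we find the asymptotic number of particles in the "Big Bang" regime without assuming transience.

## 1. Introduction

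### 1.1 Setting

Let $q$ be an irreducible generator on a finite set $V$ with $|V|\ge2$. Write $P_t$ for its semigroup, $p_t$ for its transition probabilities and $\pi$ for its stationary law. In the voter model $(\xi_t)$, site $x$ copies the type of site $y$ at rate $q(x,y)$. Put $Z_t=\sum_x\pi(x)\delta_{\xi_t(x)}$. With types $0,1$, the density is $Y_t=Z_t(\{1\})$.

The dual system consists of particles that move as independent copies of the chain and merge when they meet.

- $\mathcal P^k_t$ is the partition of $\{1,\dots,k\}$ generated by $k$ particles started from independent samples of $\pi$. Its number of blocks is $N^{(k)}_t$.
- $N_t$ is the number of particles when every site is initially occupied, and $T_{\rm coal}=\inf\{t:N_t=1\}$.
- In Kingman's coalescent each pair of blocks merges at rate 1. Started from infinitely many blocks, it has $D_t$ blocks at time $t$ and reaches one block at time $H$, where $\mathbb EH=2$.

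Let $M$ be the meeting time of two independent stationary copies of the chain. Set
$$F(t)=\mathbb P(M\le t),\qquad S(t)=1-F(t),\qquad t_{\rm meet}=\mathbb EM .$$
We use four nonincreasing measures of mixing. With $\Pi f=\pi(f)$,
$$d(t)=\max_x\|p_t(x,\cdot)-\pi\|_{\rm TV},\qquad \beta(t)=\sum_x\pi(x)\|p_t(x,\cdot)-\pi\|_{\rm TV},$$
$$\alpha(t)=\max_{0\le f\le1}\|P_tf-\Pi f\|_{L^1(\pi)},\qquad \rho(t)=\|P_t-\Pi\|_{L^2(\pi)\to L^2(\pi)}.$$
Let $t_{\rm mix}=\inf\{t:d(t)\le1/4\}$ and $t_{\rm rel}=\inf\{t:\rho(t)\le1/e\}$. For reversible chains, $t_{\rm rel}$ is the inverse spectral gap. Let $t_{\rm hit}=\max_{x,y}\mathbb E_xT_y$ be the maximal expected hitting time.

We have $\alpha\le\beta\le d$ and, by interpolation, $\alpha\le\rho\le2\sqrt d$. Also $\rho$ is submultiplicative and $d(jt_{\rm mix})\le2^{-j}$. Hence $t_{\rm rel}\le5t_{\rm mix}$.

Limits are taken along a sequence of chains with time scales $\gamma=\gamma_n>0$. We suppress the index $n$. The letters $c,C$ denote positive universal constants.

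### 1.2 Previous results

**Diffusion limits.** Cox [Co] proved the Wright–Fisher limit on tori of dimension at least two. Chen, Choi and Cox [CCC] proved it for Bernoulli initial states when $\sum_x\pi(x)^2\to0$ and one of the following holds:

- $t_{\rm mix}=o(t_{\rm meet})$;
- the chains are reversible and $t_{\rm rel}\log(e\vee t_{\rm meet}\pi_{\max}q_{\max})=o(t_{\rm meet})$, where $q_{\max}$ is the largest total jump rate.

They showed that an exponential limit for $M$ is necessary. Their necessary and sufficient condition concerns the quadratic variation of $Y$ and involves four walkers. Chen and Cox [CC] obtained Fleming–Viot limits, also with mutation, under mixing conditions of the same two kinds.

**Full coalescence.** Aldous and Fill [AF, Open Problem 14.12] conjectured that $T_{\rm coal}/t_{\rm meet}\Rightarrow H$ on vertex-transitive graphs with $t_{\rm rel}=o(t_{\rm meet})$. Oliveira [O2] proved this for reversible transitive chains with $t_{\rm mix}=o(t_{\rm meet})$. Hermon [He] closed the gap between the two conditions and conjectured an extension beyond transitivity.

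For general chains, [O2] requires $a\to0$ and $a\log(1/a)\log^4|V|\to0$, where $a=(1+q_{\max}t_{\rm mix})\pi_{\max}$. For lazy walks on graphs, Kanade, Mallmann-Trenn and Sauerwald [KMS] found the order of $\mathbb ET_{\rm coal}$ when $t_{\rm mix}\log^2|V|$ is at most the worst-case meeting time. They did not obtain a limit law.

**The Big Bang regime** $t\ll t_{\rm meet}$**.** Bramson and Griffeath [BG] found the particle density on $\mathbb Z^d$. Hermon, Li, Yao and Zhang [HLYZ] proved $\mathbb EN_t\sim2t_{\rm meet}/t$ for $t_{\rm rel}\ll t\ll t_{\rm meet}$ for reversible transitive chains of jump rate 1, under the transience assumption $t_{\rm meet}=O(|V|)$. They reach smaller times under a stronger transience assumption. They also treat configuration models and infinite graphs, which we do not.

### 1.3 New results

**Theorem 1 (two-walker criterion).** *For any sequence of chains and time scales $\gamma$, the following are equivalent.*

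(a) *$M/\gamma\Rightarrow{\rm Exp}(1)$.*

(b) *$S(\gamma)\to1/e$, and $\beta(t\gamma)\to0$ for every $t>0$.*

(b′) *$S(\gamma)\to1/e$, and $\alpha(t\gamma)\to0$ for every $t>0$.*

(c) *For every $k$, $(\mathcal P^k_{t\gamma})_{t\ge0}$ converges in law to Kingman's $k$-coalescent.*

(d) *$\pi_{\max}\to0$ and, for every compact metric type space and all initial laws under which $Z_0$ converges in law, $(Z_{t\gamma})_{t\ge0}$ converges in law to the Fleming–Viot process without mutation.*

(e) *For some $u\in(0,1)$ and i.i.d. Bernoulli$(u)$ initial types, $(Y_{t\gamma})_{t\ge0}$ converges in law to the Wright–Fisher diffusion, with generator $\frac12y(1-y)\partial_y^2$, started at $u$.*

*Moreover, for every single chain and every $\gamma>0$, putting $\varepsilon=\sup_t|S(t\gamma)-e^{-t}|$,*
$$\beta(\varepsilon^{1/12}\gamma)\le C\varepsilon^{1/96}.\tag{1}$$

Processes converge in the Skorokhod topology. Inequality (1) is a converse, for meeting times, of the classical principle that fast mixing makes hitting times almost exponential [Al].

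**Corollary 2.** *For arbitrary chains, $t_{\rm rel}=o(t_{\rm meet})$ implies (a)–(e) with $\gamma=t_{\rm meet}$.*

This contains both cases of [CCC, Theorem 2.2], and removes the logarithm and reversibility from the second.

Call a sequence **fully mean-field** at scale $\gamma$ if (a) holds and $N_{t\gamma}\Rightarrow D_t$ for every $t>0$.

**Theorem 3 (consensus).**

1. *A sequence is fully mean-field if and only if (a) holds, $t_{\rm mix}=o(\gamma)$, and $N_{t\gamma}$ is tight for every $t>0$.*
2. *In that case $\gamma\sim t_{\rm meet}$, and $T_{\rm coal}/\gamma\to H$ in law and in all moments. For any two-type initial states with $Y_0\to u$, the consensus time divided by $\gamma$ converges in law to the Wright–Fisher absorption time from $u$.*
3. *Each of the following implies that the sequence is fully mean-field at scale $t_{\rm meet}$:*
   - (i) *$t_{\rm mix}\log|V|+t_{\rm rel}\log^2|V|=o(t_{\rm meet})$;*
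   - (ii) *the chains are reversible and $t_{\rm rel}\log^2(e+t_{\rm hit}/t_{\rm meet})=o(t_{\rm meet})$.*
4. *In neither condition can $o(t_{\rm meet})$ be replaced by a bound $\delta t_{\rm meet}$, however small the constant $\delta>0$.*

Condition (i) is weaker than Oliveira's general condition, because $t_{\rm meet}\ge(1-\pi_{\max})^2/(4q_{\max}\pi_{\max})$ by [CCC, Section 2]. Condition (ii) proves Hermon's conjecture; see Section 5.4.

A chain is **transitive** if its rate-preserving permutations act transitively on $V$.

**Theorem 4 (the Aldous–Fill condition is exact).** *For transitive chains, reversible or not, the following are equivalent:*

1. *$t_{\rm rel}=o(t_{\rm meet})$;*
2. *$t_{\rm mix}=o(t_{\rm meet})$;*
3. *(a)–(e) hold for some $\gamma$;*
4. *the sequence is fully mean-field at scale $t_{\rm meet}$;*
5. *$T_{\rm coal}/t_{\rm meet}\Rightarrow H$.*

For a transitive chain let $\Gamma(t)=|V|\int_0^t\sum_yp_s(x,y)^2\,ds$. This does not depend on $x$.

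**Theorem 5 (Big Bang).** *Take transitive chains, reversible or not, and times $t=t_n>0$ such that $\Gamma(\lambda t)/\Gamma(t)\to1$ for every $\lambda>0$. Then*
$$\frac{t\,N_t}{2\Gamma(t)}\to1\quad\text{in }L^2 .$$
*The hypothesis holds, with $\Gamma(t)\sim t_{\rm meet}$, whenever $t_{\rm rel}\ll t\ll t_{\rm meet}$.*

For non-transitive chains we do not reduce the tightness condition in Theorem 3(1) to an exact two-walker criterion. For such chains we have the sufficient conditions (i) and (ii).

## 2. Tools

Let $X^1,X^2,\dots$ be independent stationary copies of the chain, indexed by $\mathbb R$. We call them *walkers*. For a closed interval $I$, let $A_{ij}(I)$ be the event that walkers $i$ and $j$ meet during $I$. Put
$$\phi_I=\mathbb P(A_{12}(I)\mid X^1),\qquad \phi_t=\phi_{[0,t]}.$$
Then $\mathbb E\phi_I=F(|I|)$, and $F$ is continuous and subadditive.

In the graphical construction, arrows $x\to y$ occur at rate $q(x,y)$ and particles follow them. This makes the occupied set monotone in the initial set. In particular, we can couple so that $N^{(k)}_t\uparrow N_t$ as $k\to\infty$.

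**Lemma 6 (changing walkers).** *Take finitely many independent copies of the chain, with any starting points. Suppose that each particle of a system follows one of them, that particles at the same site merge, and that at finitely many stopping times a particle may switch to another copy at its current site. Then the particles form a coalescing system.*

*Proof.* Distinct particles follow distinct copies. So a particle at $x$ jumps to $y$ with intensity $q(x,y)$, and no two particles jump together. This is the martingale problem of the coalescing system, which has a unique solution. ∎

We use the lemma mainly in two ways.

- **Lowest-index rule.** Each block follows the walker of its least element.
- **Removal rules**, an idea of Oliveira [O1]. Suppose walkers are removed at stopping times, and only when they share a site with a walker that remains. Move any particle on the removed walker to that one. Then the number of particles is at most the number of remaining walkers.

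**Lemma 7 (pairing).** *For every integer $r\ge1$, $\ \mathbb E\phi_t^{2r-1}\le(2r-1)!!\,F(t)^r$. In particular,*
$$\mathbb E\phi_t^2\le\sqrt3\,F(t)^{3/2},\qquad \mathbb E\phi_t^5\le15F(t)^3 .\tag{2}$$

*Proof.* The moment $\mathbb E\phi_t^{2r-1}$ is the probability that walkers $2,\dots,2r$ all meet walker 1 by time $t$. Under the lowest-index rule this forces a single block. So the moment is at most $\mathbb P(N_t^{(2r)}=1)$.

Now use a different rule, based on the classical parity relation with annihilating walks [Gr]. When a block of odd size merges with one of even size, the union follows the walker of the odd block. In other mergers it follows either walker. When two odd blocks merge, pair the two walkers they were following.

By induction, all elements of an even block are paired, and in an odd block only the followed walker is unpaired. Paired walkers have met. So a single block at time $t$ requires one of the $(2r-1)!!$ perfect matchings to consist of pairs that have met. Each matching does so with probability $F(t)^r$.

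The first bound in (2) follows from $(\mathbb E\phi_t^2)^2\le\mathbb E\phi_t\,\mathbb E\phi_t^3$. ∎

## 3. Exponential meeting forces mixing

This section proves (1). We first decompose at the first meeting in the past and the last meeting in the future.

**Lemma 8.** *Let $I=[-s,0]$ and $J=[0,t]$. There are independent $V$-valued variables $U,W$ and a variable $R\ge0$ such that, for all $u,w\in V$,*
$$\mathbb E[\phi_I;X^1_{-s}=u]=F(s)\mathbb P(U=u),\qquad \mathbb E[\phi_J;X^1_t=w]=F(t)\mathbb P(W=w),\tag{3}$$
$$\mathbb E[\phi_I\phi_J;X^1_{-s}=u,X^1_t=w]=F(s)F(t)\,\mathbb E[R;U=u,W=w],\tag{4}$$
$$\mathbb P(A_{12}(I)\cap A_{12}(J))=F(s)F(t)\,\mathbb ER^2 .\tag{5}$$

*Proof.* On $A_{12}(I)$, let $\sigma$ be the first meeting time in $I$, and define
$$a(x)=p_{-\sigma}(X^1_\sigma,x)/\pi(x).$$
This is a random probability density with respect to $\pi$. From now on let $(U,a)$ have the conditional law of $(X^1_{-s},a)$ given $A_{12}(I)$. After $\sigma$ the two walkers are independent copies started from the same site. Hence
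$$\mathbb P(A_{12}(I),X^1_{-s}=u\mid X^1_0=x,X^2_0=y)=F(s)\,\mathbb E[a(x)a(y);U=u].\tag{6}$$

The time-reversed walkers are also independent stationary copies of one Markov chain. Almost surely no two walkers jump together and none jumps at an endpoint of $J$, so reversal does not alter the meeting event. The same argument therefore gives a pair $(W,b)$, with $b$ a random density, such that
$$\mathbb P(A_{12}(J),X^1_t=w\mid X^1_0=x,X^2_0=y)=F(t)\,\mathbb E[b(x)b(y);W=w].\tag{7}$$
Take $(U,a)$ and $(W,b)$ independent, and set $R=\sum_x\pi(x)a(x)b(x)$.

Integrating (6) and (7) against $\pi\otimes\pi$ gives (3). Past and future are independent given the positions at time 0. So multiplying (6) by (7), summing over $u,w$ and integrating gives (5).

The left side of (4) equals $\mathbb P(A_{12}(I),A_{13}(J),X^1_{-s}=u,X^1_t=w)$. Multiply (6) at $(x,y)$ by (7) at $(x,z)$ and integrate over $x,y,z$. The factors $a(y)$ and $b(z)$ integrate to 1, which gives (4). ∎

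By inclusion–exclusion, the left side of (5) is $F(s)+F(t)-F(s+t)$. Therefore
$$S(s+t)-S(s)S(t)=F(s)F(t)\,(\mathbb ER^2-1).\tag{8}$$

Now take $s=t$, abbreviate $F=F(t)$, and define
$$\kappa=\kappa(t)=\frac{S(2t)-S(t)^2}{F^2}=\mathbb ER^2-1,\qquad v=v(t)=\Big\|\frac{\phi_t}{F}-1\Big\|_2 .$$
Summing (4) gives $\operatorname{Cov}(\phi_I,\phi_J)=F^2(\mathbb ER-1)$, so $|\mathbb ER-1|\le v^2$. Since $0\le\mathbb E(R-1)^2=\kappa-2(\mathbb ER-1)$, we obtain
$$2\operatorname{Cov}(\phi_I,\phi_J)\le\kappa F^2,\qquad \mathbb E(R-1)^2\le|\kappa|+2v^2 .\tag{9}$$

**Lemma 9.** *For every $t>0$, $\ 2\beta(2t)\le6v+v^2+\sqrt{|\kappa|}$.*

*Proof.* The left side is the $\ell^1$ distance between the law of $(X^1_{-t},X^1_t)$ and $\pi\otimes\pi$. We pass from one to the other in three steps.

First, weight the law by $\phi_I\phi_J/F^2$. This moves it by at most $\mathbb E|\phi_I\phi_J/F^2-1|\le2v+v^2$. By (4), the result is the law of $(U,W)$ weighted by $R$.

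Second, remove the weight $R$. By (9) this costs at most $\mathbb E|R-1|\le\sqrt{|\kappa|}+\sqrt2\,v$.

Third, $U$ and $W$ are independent, and by (3) the law of each is within $v$ of $\pi$ in $\ell^1$. This costs $2v$. ∎

It remains to make $v$ small. We do so by repeatedly doubling the time.

**Lemma 10.** *If $|\kappa(t)|\le1$ and $F(t)\le1/20$, then*
$$v(2t)\le\tfrac34v(t)+\sqrt{|\kappa(t)|}+2F(t)^{1/8}.$$

*Proof.* Write $\phi_{I\cup J}=\phi_I+\phi_J-\psi$, where $\psi=\mathbb P(A_{12}(I)\cap A_{12}(J)\mid X^1)$. By (9),
$$\operatorname{Var}(\phi_I+\phi_J)\le(2v^2+|\kappa|)F^2 .$$
We have $0\le\psi\le\phi_J$ and $\mathbb E\psi=(1+\kappa)F^2\le2F^2$. Hölder's inequality and (2) give
$$\mathbb E\psi^2\le(\mathbb E\psi)^{3/4}(\mathbb E\psi^5)^{1/4}\le(2F^2)^{3/4}(15F^3)^{1/4}\le4F^{9/4}.$$
Hence $F(2t)\,v(2t)\le F\cdot(\sqrt2\,v+\sqrt{|\kappa|}+2F^{1/8})$. Finally, $F(2t)=2F-\mathbb E\psi\ge1.9F$ and $\sqrt2/1.9<3/4$. ∎

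**Proof of (1).** Rescale time so that $\gamma=1$. We may assume that $\varepsilon$ is smaller than a universal constant. For $t\in[\varepsilon^{1/3},\varepsilon^{1/12}]$ we then have $t/2\le F(t)\le2t$ and $|S(2t)-S(t)^2|\le3\varepsilon$. So $|\kappa(t)|\le12\varepsilon^{1/3}$, and Lemma 10 gives
$$v(2t)\le\tfrac34v(t)+C\varepsilon^{1/96}.$$

Let $t_j=2^j\varepsilon^{1/3}$, and let $m$ be maximal with $2t_m\le\varepsilon^{1/12}$. Then $2^m\ge\varepsilon^{-1/4}/4$. Since $3/4<2^{-2/5}$, we get $(3/4)^m\le C\varepsilon^{1/10}$. By (2), $v(t_0)\le CF(t_0)^{-1/4}\le C\varepsilon^{-1/12}$. Iterating,
$$v(t_m)\le C\varepsilon^{1/10-1/12}+C\varepsilon^{1/96}\le C\varepsilon^{1/96}.$$
Lemma 9 at $t_m$ and the monotonicity of $\beta$ give (1). ∎

## 4. Proofs of Theorem 1 and Corollary 2

For Theorem 1, rescale so that $\gamma=1$.

**(a)⇒(b)⇒(b′).** Under (a), $S$ converges uniformly to $e^{-t}$. Apply (1), and then $\alpha\le\beta$.

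**(b′)⇒(a).** Replacing $P_\eta$ by $\Pi$ one coordinate at a time gives $\|P_\eta^{\otimes k}g-\pi^{\otimes k}(g)\|_1\le k\alpha(\eta)$ for $g:V^k\to[0,1]$. So if $A$ depends on $k$ walkers up to some time $s$, and $B$ depends on them from time $s+\eta$ on, then
$$|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|\le k\alpha(\eta).\tag{10}$$

By Helly's theorem, any subsequence has a further subsequence along which $S$ converges pointwise to some $S_\infty$. Place $m$ separated intervals of length $1/(2m)$ in $[0,1]$. By (10), $e^{-1}=S_\infty(1)\le S_\infty(1/(2m))^m$. Hence $S_\infty(0+)=1$.

Ignoring meetings in $[s,s+\eta]$ and using (10) gives, for $0<\eta<t$,
$$|S(s+t)-S(s)S(t)|\le2F(\eta)+2\alpha(\eta).$$
Let $n\to\infty$ and then $\eta\to0$. Thus $S_\infty$ is multiplicative and monotone, so $S_\infty(t)=e^{-t}$.

**(a)⇒(c).** Fix $k$, a horizon $T$, and $\delta=T/\ell\le1$ with $\ell$ an integer. Let $G_j$ be the graph on $\{1,\dots,k\}$ whose edges are the pairs of walkers that meet in $[(j-1)\delta,j\delta]$.

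Deleting the first $\eta$ time units of each interval changes some $G_j$ with probability at most $\ell k^2F(\eta)$. The modified graphs are asymptotically independent by (b′) and (10). Letting $\eta\to0$ shows that $G_1,\dots,G_\ell$ are asymptotically independent.

Two given disjoint edges lie in $G_j$ with probability $F(\delta)^2$. Two given adjacent edges do so with probability $\mathbb E\phi_\delta^2\le\sqrt3F(\delta)^{3/2}$. So $G_j$ has more than one edge with probability $O_k(\delta^{3/2})+o(1)$. It consists of a given single edge with probability $\delta+O_k(\delta^{3/2})+o(1)$.

Construct Kingman's coalescent from independent rate-1 Poisson clocks on pairs. A ring of $\{i,j\}$ merges two blocks if $i$ and $j$ are their least elements. The graphs of rings in successive intervals are independent and obey the same estimates.

We can therefore couple the two sequences of graphs so that they agree, and each graph has at most one edge, outside an event of probability $O_k(T\sqrt\delta)+o(1)$. The initial positions are distinct with probability tending to 1, since $F(0)\to0$. When all this holds, the lowest-index rule makes the same mergers in $[0,T]$ as the coalescent, in the same order, at times differing by at most $\delta$. Let $\delta\to0$.

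**(c)⇒(a).** Take $k=2$.

**(a)⇒(d).** We may use (b) and (c). First, $\pi_{\max}^2\le F(0)\to0$.

Let $f_1,\dots,f_k$ be continuous $[0,1]$-valued functions on the type space. Put $f_B=\prod_{i\in B}f_i$ and $\Phi(\mu)=\prod_i\mu(f_i)$. Duality gives
$$\mathbb E_\xi\Phi(Z_t)=\mathbb E\prod_{B\in\mathcal P^k_t}f_B\big(\xi(X_t^{\min B})\big).$$
Replacing $\mathcal P^k_t$ by $\mathcal P^k_{t-\eta}$ costs at most $k^2F(\eta)$. Conditioning on the walkers up to time $t-\eta$ then turns each factor into $P_\eta(f_B\circ\xi)(X^{\min B}_{t-\eta})$. All the walkers are stationary, so
$$\Big|\mathbb E_\xi\Phi(Z_t)-\mathbb E\prod_{B\in\mathcal P^k_{t-\eta}}Z_0(f_B)\Big|\le k^2F(\eta)+k\beta(\eta).$$

The Fleming–Viot semigroup $\mathcal T_t$ is the Feller semigroup with $\mathcal T_t\Phi(\mu)=\mathbb E\prod_B\mu(f_B)$, where $B$ runs over the blocks of Kingman's $k$-coalescent at time $t$. Letting $n\to\infty$ and then $\eta\to0$, we obtain
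$$\sup_\xi|\mathbb E_\xi\Phi(Z_t)-\mathcal T_t\Phi(Z_0)|\to0 .$$
By Stone–Weierstrass this extends to all continuous $\Phi$. The Markov property then gives convergence of finite-dimensional distributions.

For $0\le f\le1$, duality gives $\mathbb E_\xi Z_t(f)=Z_0(f)$. Comparing two coalescing particles with two independent ones gives $\mathbb E_\xi Z_t(f)^2\le Z_0(f)^2+F(t)$. Hence
$$\sup_\xi\mathbb E_\xi\big(Z_t(f)-Z_0(f)\big)^2\le F(t).$$
By the strong Markov property, Aldous's tightness criterion holds. The state space of $Z$ is compact, so (d) follows.

**(d)⇒(e)⇒(a).** For Bernoulli initial types, $\operatorname{Var}Y_0\le\pi_{\max}\to0$. So (e) is a special case of (d). By duality, $\mathbb E[Y_t(1-Y_t)]=u(1-u)S(t)$. The same expectation for the diffusion is $u(1-u)e^{-t}$, which gives (a). Theorem 1 is proved. ∎

For the corollary and the next section, put
$$S_m(t)=\mathbb E(1-\phi_t)^m .$$
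This is the probability that one walker avoids $m$ others during $[0,t]$. In particular $S_1=S$.

**Lemma 11.** *For integers $m,j\ge1$ and $r,s\ge0$, $\ S_m(j(r+2s))\le(S_m(r)+2\rho(s))^j$.*

*Proof.* Work on $L^2(\pi^{\otimes(m+1)})$, with product semigroup $\mathbf P_s$ and projection $\mathbf\Pi$ onto constants. Since $P_s$ preserves both the constants and their orthogonal complement, $\|\mathbf P_s-\mathbf\Pi\|=\rho(s)$.

Let $\mathbf K_r$ be the product semigroup killed when walker 1 meets another walker. It is a contraction, and $\|\mathbf\Pi\mathbf K_r\mathbf\Pi\|=S_m(r)$. So $\|\mathbf P_s\mathbf K_r\mathbf P_s\|\le S_m(r)+2\rho(s)$. Finally, $S_m(j(r+2s))\le\langle1,(\mathbf P_s\mathbf K_r\mathbf P_s)^j1\rangle$. ∎

**Proof of Corollary 2.** Put $\tau=t_{\rm rel}$ and $\gamma=\inf\{t:S(t)\le1/e\}$. Since $e^{-1}+2e^{-3}<1/2$, Lemma 11 gives $S(j(\gamma+6\tau))\le2^{-j}$. So $t_{\rm meet}\le2(\gamma+6\tau)$, and the hypothesis forces $\tau=o(\gamma)$.

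In particular $\gamma>0$ and $S(\gamma)=1/e$ for large $n$. As $\alpha\le\rho$, condition (b′) holds. The tail bound makes $M/\gamma$ uniformly integrable, so $t_{\rm meet}\sim\gamma$. ∎

## 5. Proof of Theorem 3

### 5.1 Parts 1 and 2

Rescale so that $\gamma=1$. Let $D^{(k)}_t$ count the blocks of Kingman's $k$-coalescent, so that $D_t^{(k)}\uparrow D_t$.

**Sufficiency.** From $N_t\ge N_t^{(k)}$ and (c), we get $\liminf\mathbb P(N_t>j)\ge\mathbb P(D_t>j)$.

For the reverse bound, fix $0<\eta<t/2$ and choose $k$ with $\limsup\mathbb P(N_\eta>k)\le\eta$. On $\{N_\eta\le k\}$, continue the particles using $k$ independent walkers. At time $2\eta$ these agree with an i.i.d. sample from $\pi$ under a suitable coupling, outside probability $kd(\eta)\to0$. By monotonicity and (c),
$$\limsup\mathbb P(N_t>j)\le\eta+\mathbb P(D_{t-2\eta}>j).$$
Let $\eta\to0$.

**Necessity.** Condition (a) and tightness are immediate. Since $N_t\ge N^{(k)}_t$, and their laws converge to those of $D_t$ and $D^{(k)}_t$,
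$$\lim_{k\to\infty}\limsup_{n\to\infty}\mathbb P(N_t\ne N^{(k)}_t)=0 .\tag{11}$$
When $N_t=N_t^{(k)}$, the particle started from any site $x$ sits with one of the $k$ sampled particles. Each of those has law $\pi$. The Markov property at time $t$ therefore gives
$$d(2t)\le\mathbb P(N_t\ne N_t^{(k)})+k\beta(t).$$
By (b) and (11), $d(2t)\to0$ for every $t>0$.

**Part 2.** We have $\{T_{\rm coal}>t\}=\{N_t>1\}$, so $T_{\rm coal}\Rightarrow H$. By monotonicity, $\mathbb P(T_{\rm coal}>t)$ is submultiplicative in $t$. This gives uniform exponential tails, and so all moments converge. Since $M$ is stochastically smaller than $T_{\rm coal}$, also $t_{\rm meet}\to1$.

By duality, $|\mathbb P_\xi(\xi_t\equiv1)-\mathbb E_\xi Y_t^k|\le\mathbb P(N_t\ne N_t^{(k)})$. Let $n\to\infty$ and then $k\to\infty$, using (d) and (11). Then $\mathbb P_\xi(\xi_t\equiv1)$ converges to the probability that the diffusion is at 1 at time $t$. The same argument applies to type 0.

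### 5.2 Part 3

Both conditions imply $\tau:=t_{\rm rel}=o(t_{\rm meet})$. Take $\gamma\sim t_{\rm meet}$ as in the proof of Corollary 2. Then (a) holds, and for large $n$ we have $S(\gamma)=1/e$ and $\tau\le\gamma$.

Under (i), clearly $t_{\rm mix}=o(\gamma)$. Under (ii), this follows from Hermon's inequality $t_{\rm mix}\le C\tau\log(e+t_{\rm hit}/\tau)$ for reversible chains [He, Theorem 1], because the logarithm is at most $\log(e+t_{\rm hit}/\gamma)+\log(\gamma/\tau)$.

It remains to prove tightness. For $m\ge2$ let $\theta(m)=\inf\{t:S_m(t)\le m^{-3}\}$.

**Step 1. We show that**
$$\theta(m)\le C\Big(\frac\gamma m+\sqrt{\tau\gamma}\Big)\log m .\tag{12}$$

Let $I_1,I_2,\dots$ be consecutive intervals of length $\tau$ starting at 0. Functions of the walkers on $I_i$ and on $I_j$, for $i\ne j$, have correlation at most $e^{-(|i-j|-1)}$. So a sum of $\ell$ time-shifted copies of one such function $g$ has variance at most $5\ell\,\mathbb Eg^2$.

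Apply this to the indicators of $A_{12}(I_i)$, with $\ell=\lfloor\gamma/\tau\rfloor$. Their sum vanishes with probability at least $S(\gamma)=1/e$. Chebyshev's inequality gives $1/e\le5/(\ell F(\tau))$, so
$$F(\tau)\le C\tau/\gamma .$$

Let $1\le m\le\sqrt{\gamma/\tau}$, $r=\gamma/m\ge\tau$ and $\ell=\lceil r/\tau\rceil$. Since $\phi_r\le\sum_{i\le\ell}\phi_{I_i}$, the variance bound and (2) give
$$\mathbb E\phi_r^2\le(\ell F(\tau))^2+C\ell F(\tau)^{3/2}\le\frac C{m^2}+\frac Cm\sqrt{\frac\tau\gamma}\le\frac C{m^2}.$$
By subadditivity, $\mathbb E\phi_r\ge F(\gamma)/m\ge1/(2m)$. The Paley–Zygmund inequality yields $\mathbb P(\phi_r\ge1/(4m))\ge c$. Hence $S_m(r)\le1-c$.

Lemma 11, with $s$ a large constant multiple of $\tau$, now gives $S_m(t)\le Ce^{-cmt/\gamma}$ for all $t$. For larger $m$, use that $S_m$ is nonincreasing in $m$. This proves (12).

**Step 2. For reversible chains,**
$$\theta(m)\le3t_{\rm hit}\frac{\log m}m .\tag{13}$$

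This is Oliveira's meeting-time argument [O1]. The semigroup killed at a site $x$ is self-adjoint, with norm $e^{-\lambda_xs}$ at time $s$. Here $1/\lambda_x$ is the mean hitting time of $x$ from a quasi-stationary law, so $1/\lambda_x\le t_{\rm hit}$. Multiplying these norms over the intervals on which $X^1$ is constant gives $1-\phi_t\le e^{-t/t_{\rm hit}}$. This proves (13).

**Step 3. A removal schedule.** Fix $k\ge3$ and put $m_j=k^{2^j}$. Start $m_J$ stationary walkers. Run consecutive epochs $j=J-1,\dots,0$, of lengths $\theta(m_j)$. During epoch $j$, remove a walker with index in $(m_j,m_{j+1}]$ when it meets one with index at most $m_j$. The latter are all present throughout that epoch.

The expected number of survivors with index above $k$ is at most $\sum_jm_{j+1}m_j^{-3}\le2/k$. By Lemma 6,
$$\mathbb P\big(N^{(m_J)}_{\Theta_J}>k\big)\le\frac2k,\qquad \Theta_J=\sum_{j<J}\theta(m_j).\tag{14}$$

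*Under (i)*, first run for time $s=\lceil2\log_2|V|\rceil t_{\rm mix}=o(\gamma)$. Independent walkers started from all sites can then be coupled with an i.i.d. sample from $\pi$, outside probability $1/|V|\to0$. Take $J$ minimal with $m_J\ge|V|$. By (12),
$$\Theta_J\le C\gamma\frac{\log k}k+C\sqrt{\tau\gamma}\log|V|=C\gamma\frac{\log k}k+o(\gamma).$$

*Under (ii)*, let $J\to\infty$ in (14) to get $\mathbb P(N_{\Theta_\infty}>k)\le2/k$. Put $L=e+t_{\rm hit}/\sqrt{\tau\gamma}$. Use (12) when $m_j\le L$ and (13) when $m_j>L$. This gives
$$\Theta_\infty\le C\gamma\frac{\log k}k+C\sqrt{\tau\gamma}\log L .$$
The last term is $o(\gamma)$ by (ii), since $\log L\le\log(e+t_{\rm hit}/\gamma)+\frac12\log(\gamma/\tau)$.

In both cases $\limsup\mathbb P(N_{t\gamma}>k)\le2/k$ whenever $t>C(\log k)/k$. This is the required tightness.

### 5.3 Part 4

The example uses the hub mechanism of [KMS]. Fix $A>0$ and put $p=A/\log n$. On $V=\{0,\dots,n\}$, let $\pi(0)=p$, let $\pi(x)=(1-p)/n$ for $x\ne0$, and let $q(x,y)=\pi(y)$ for $x\neq y$. This chain is reversible, with $t_{\rm rel}=1$, $t_{\rm mix}\le\log4$ and $t_{\rm hit}\sim n$.

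Counting entrances to the diagonal gives $F(t)\le(1+2t)\sum_x\pi(x)^2$. From any starting points, two walkers are both at 0 at time 1 with probability at least $cp^2$. Hence $t_{\rm meet}\asymp p^{-2}$. For large $n$, the left sides of (i) and (ii) are therefore at most $CA^2t_{\rm meet}$.

When $k\le\sqrt n$ particles are outside 0, their number decreases at rate at most $kp+k^2/n\le2kp$. So $T_{\rm coal}$ stochastically dominates a sum of independent exponentials with rates $2kp$, for $2\le k\le\sqrt n$. This sum has mean asymptotic to $(\log n)/(4p)$ and variance $O(p^{-2})$.

Thus $T_{\rm coal}\ge cA\,t_{\rm meet}$ with probability tending to 1, whereas $\mathbb P(H<cA)>0$. The mean-field law fails for every $A>0$. Theorem 3 is proved. ∎

### 5.4 Hermon's conjecture

For any chain put $\chi_x(s)=\sum_yp_s(x,y)^2/\pi(y)\ge1$ and $\Gamma_x(t)=\int_0^t\chi_x(s)\,ds$. Define the collision local time
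$$\mathcal L(I)=\int_I\frac{\mathbf 1\{X^1_s=X^2_s\}}{\pi(X^1_s)}\,ds .$$
The mean of $\mathcal L([0,t])$ is $t$ in stationarity, and is $\Gamma_x(t)$ when both walkers start at $x$. The strong Markov property gives
$$t=\mathbb E[\Gamma_{X^1_M}(t-M);M\le t].\tag{15}$$
Subtracting $\mathbb E(t-M)_+$ and letting $t\to\infty$,
$$t_{\rm meet}=\mathbb E\int_0^\infty(\chi_{X^1_M}(s)-1)\,ds .\tag{16}$$

Hermon [He, Section 1] conjectured the mean-field law of $T_{\rm coal}$ for reversible chains satisfying
$$\max\pi\asymp\min\pi,\qquad \max_x\mathbb E_\pi T_x\asymp\min_x\mathbb E_\pi T_x,\qquad t_{\rm rel}=o(t_{\rm hit}).$$
For reversible chains, $\int_0^\infty(\chi_x-1)\,ds=\frac12\mathbb E_\pi T_x$ [AF, Chapter 2], and $t_{\rm hit}\le2\max_x\mathbb E_\pi T_x$ [LP, Lemma 10.2]. So (16) gives $t_{\rm hit}=O(t_{\rm meet})$, as Hermon anticipated. Condition (ii) applies and proves the conjecture, even without the assumption on $\pi$.

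## 6. Transitive chains

Here $\pi$ is uniform, and $\chi_x=\chi$ and $\Gamma_x=\Gamma$ do not depend on $x$. From (15), for $r,s>0$,
$$\frac s{\Gamma(s)}\le F(s)\le\frac{s+r}{\Gamma(r)} .\tag{17}$$

The next bound is known, up to constants, for symmetric rates [HLYZ]. The removal schedule in its proof is adapted from [O1].

**Lemma 12.** *For every transitive chain and every $t>0$, $\ 1/F(t)\le\mathbb EN_t\le68/F(t)$.*

*Proof.* The squared $\pi$-masses of the $N_t$ blocks sum to at least $1/N_t$, and this sum has mean $F(t)$. Jensen's inequality gives the lower bound.

By transitivity, all rows and all columns of $p_s$ have the same $\ell^2$ norm. So $|V|p_s(x,y)\le\chi(s/2)$ by Cauchy–Schwarz. For any fixed step path $h$, the variable $|V|\int_0^t\mathbf 1\{X^2_s=h_s\}\,ds$ thus has mean $t$ and second moment at most $4t\Gamma(t)$. The second moment method and (17) give
$$\phi_t\ge\frac t{4\Gamma(t)}\ge\frac{F(t)}8\qquad\text{almost surely.}\tag{18}$$

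Let $m=\lceil16/F(t)\rceil$, and take groups $B_0,\dots,B_J$ of stationary walkers with $|B_j|=2^jm$. During $[2^{-j-1}t,2^{-j}t]$, remove any walker in a group of index above $j$ that meets a walker of $B_j$. No walker of $B_j$ is removed before this interval ends.

By subadditivity, $F(2^{-j-1}t)\ge2^{-j-1}F(t)$. Condition on the path of a walker of $B_i$. By (18) and the independence of the groups, it survives with probability at most
$$\prod_{j<i}\exp\big(-2^jm\cdot2^{-j-1}F(t)/8\big)\le e^{-i}.$$
The expected number of survivors is at most $m\sum_i(2/e)^i\le4m\le68/F(t)$. Apply Lemma 6 and let $J\to\infty$. ∎

**Proof of Theorem 4.** We have 2⇒1 because $t_{\rm rel}\le5t_{\rm mix}$, and 1⇒3 by Corollary 2.

Assume 3. By transitivity $d=\beta$, so (b) gives $t_{\rm mix}=o(\gamma)$. Lemma 12 gives tightness of $N_{t\gamma}$. By Theorem 3, the sequence is fully mean-field and $\gamma\sim t_{\rm meet}$. This proves 2 and 4. Theorem 3 also gives 4⇒5.

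Assume 5, and rescale so that $t_{\rm meet}=1$. In Lemma 8, transitivity gives
$$\mathbb Ea(x)=\mathbb P(A_{12}(I)\mid X_0^1=x)/F(s)=1 .$$
So $\mathbb ER=1$, and (8) yields $S(s+t)\ge S(s)S(t)$. Hence, for every $j$,
$$\limsup S(t)^j\le\limsup S(jt)\le\mathbb P(H>jt)\le Ce^{-jt}.$$
The last bound holds because $H$ is a sum of independent exponentials with rates $1,3,6,\dots$. Letting $j\to\infty$ gives $\limsup S(t)\le e^{-t}$.

On the other hand, $\int_0^\infty S=1$, and $S$ has uniform exponential tails as in Section 5.1. So every subsequential limit of $S$ equals $e^{-t}$ for $t>0$. This is (a). ∎

Theorem 5 uses the negative correlation inequality of Arratia [Ar] and van den Berg and Kesten [BK]. We include a proof valid for every chain.

**Lemma 13.** *For distinct sites $z_1,\dots,z_k$, the probability that all are occupied at time $t$ is at most the product of their occupation probabilities.*

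*Proof.* Let $\zeta^i_s$ be the set of sites at time $t-s$ from which the arrows lead to $z_i$ at time $t$. These are disjoint voter clusters, and $z_i$ is occupied exactly when $\zeta^i_t\neq\emptyset$.

Let $f_s(A)$ be the probability that a voter cluster started from $A$ survives for time $s$. It is increasing in $A$, and each $f_{t-s}(\zeta^i_s)$ is a nonnegative martingale. At each jump, at most one cluster gains a site and at most one loses a site. The cross term in the jump of the product of these martingales is therefore nonpositive. So the product is a supermartingale. Compare its means at $s=0$ and $s=t$. ∎

**Proof of Theorem 5.** We derive the rate equation of van den Berg and Kesten [BK]. Rescale so that $t_n=1$, and put $g=\Gamma(1)$. Since $\Gamma(2)-\Gamma(1)\ge1$, the hypothesis forces $g\to\infty$. By (17), with $r$ arbitrarily small,
$$gF(s)\to s\qquad(s>0).\tag{19}$$

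Fix $0<\eta<\delta$. Let $h(x,y)$ be the probability that walkers started at $x$ and $y$ meet during $[\eta,\delta]$. The strong Markov property and Cauchy–Schwarz give
$$h(x,y)\,\Gamma(\delta)\le\mathbb E_{x,y}\mathcal L([\eta,2\delta])\le\Gamma(2\delta)-\Gamma(\eta).$$
So $\max h\to0$. The average of $h$ over $V^2$ is $F(\delta-\eta)$.

Fix $s>0$ and put $u=\mathbb EN_s$. Each site is occupied at time $s$ with probability $u/|V|$. Define
$$\Delta(x,y)=(u/|V|)^2-\mathbf 1\{x\ne y\}\,\mathbb P(x\text{ and }y\text{ are occupied at time }s).$$
Lemma 13 gives $\Delta\ge0$. The key point is that also
$$\sum_{x,y}\Delta(x,y)=u^2-\mathbb E[N_s(N_s-1)]\le u .\tag{20}$$

Start independent walkers from the sites occupied at time $s$. Let $G$ be their meeting graph over the next $\delta$ time units, with $e(G)$ edges and degrees $\deg(x)$. By $\Delta\ge0$ and (20),
$$u^2F(\delta-\eta)-u\max h\le2\,\mathbb Ee(G)\le u^2F(\delta).\tag{21}$$

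Next, $\mathbb E\phi_\delta^2\le2F(\delta)^2$. Indeed, when walker 1 first meets walker 2, walker 3 is independent and stationary. By transitivity it meets walker 1 in the following $\delta$ time units with probability $F(\delta)$. The factor 2 accounts for the opposite order. Lemma 13 with three sites now gives
$$\mathbb E\sum_x\deg(x)(\deg(x)-1)\le2u^3F(\delta)^2 .\tag{22}$$

Under the lowest-index rule, distinct mergers use distinct edges of $G$, and each isolated edge causes a merger. Thus
$$e(G)-\sum_x\deg(x)(\deg(x)-1)\le N_s-N_{s+\delta}\le e(G).\tag{23}$$

Let $w$ be any subsequential pointwise limit of the monotone functions $s\mapsto\mathbb EN_s/g$. By Lemma 12 and (19), $1/s\le w(s)\le68/s$. Take expectations in (23), divide by $g$, and use (19), (21) and (22). Letting $n\to\infty$ and then $\eta\to0$,
$$\big|w(s)-w(s+\delta)-\tfrac12w(s)^2\delta\big|\le2w(s)^3\delta^2 .$$
So $w$ is locally Lipschitz and $w'=-w^2/2$. Since $w(0+)=\infty$, we get $w(s)=2/s$. Hence $\mathbb EN_1\sim2g\to\infty$. By Lemma 13, $\operatorname{Var}N_1\le\mathbb EN_1$, which gives convergence in $L^2$.

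For the last assertion, note that $\chi(s)-1=\|p_s(x,\cdot)/\pi-1\|^2_{L^2(\pi)}$. Hence $\chi(s+r)-1\le\rho(r)^2(\chi(s)-1)$. Integrating in $s$ and using (16),
$$(1-\rho(r)^2)\,t_{\rm meet}\le\Gamma(r)-r\le t_{\rm meet}.$$
If $t_{\rm rel}\ll t\ll t_{\rm meet}$, this gives $\Gamma(\lambda t)\sim t_{\rm meet}$ for every $\lambda>0$. ∎
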